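\documentclass[pra,twocolumn]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{braket}
\usepackage{dsfont}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathds{1}}
\newcommand{\op}[2]{|#1\rangle\langle #2|}

\begin{document}

\title{Role of hidden bases and classical filtering in quantum key distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which two-qubit states give a secret key when each copy is measured on arrival and all further processing is classical. We show that every entangled state does, with security against general attacks. The same holds for one-copy distillable states in any finite dimension. The parties never announce their measurement bases, and they replace quantum filtering by a randomized selection of their private records. With this processing the six-state protocol tolerates every error rate below $1/3$, which is optimal, and BB84 tolerates every error rate below $3/14\approx21.4\%$. Both values exceed the thresholds of $27.6\%$ and $20\%$ that were recently proved optimal for classical processing with announced bases. Thus entanglement, rather than Bell-CHSH violation, is the exact resource for single-copy key distribution with two qubits, and basis announcement strictly lowers the tolerable noise.
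\end{abstract}

\maketitle

\section{Introduction}

In quantum key distribution (QKD), Alice and Bob turn the outcomes of quantum measurements into a key that is secret from an eavesdropper, Eve~\cite{BB84,E91,Bruss}. Their data must be incompatible with a separable state for this to be possible~\cite{CLL}. The converse depends on the available operations. Every entangled two-qubit state gives a key if the parties can process several copies coherently~\cite{HHH97}. In practice, however, each signal is measured when it arrives. It is therefore natural to ask which states are useful at the single-copy level.

Singh, Ghosh, Arvind and Goyal~\cite{Singh} studied this question through Bell-CHSH violation and local filtering. They considered protocols whose key rate depends only on the quantum bit error rate (QBER), and assumed that the final correlations must violate the CHSH inequality. They obtained a critical QBER of $(2-\sqrt2)/4\approx14.6\%$ and a class of entangled states that stay useless after filtering. Earlier, Ac\'in, Masanes and Gisin~\cite{AMG} had shown that all entangled two-qubit states, and all one-copy distillable states, give a key if Eve is restricted to individual attacks.

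Against general attacks, the best known thresholds come from two-way advantage distillation~\cite{Maurer,GL}. They are $20\%$ for BB84 and $(5-\sqrt5)/10\approx27.6\%$ for the six-state protocol~\cite{Chau}, while entanglement persists up to $25\%$ and $1/3$. Whether these gaps can be closed was a long-standing question~\cite{Acin06,BaeAcin,KL}. Sun, Bhatti and Elkouss~\cite{SBE}, Mishra and Senthilkumar~\cite{MS}, and Shi \textit{et al.}~\cite{Shi} recently proved that no classical post-processing improves on $20\%$ and $27.6\%$. The value $1/3$ has been reached only with quantum gates between different copies~\cite{Shi}. The value $25\%$ has been reached with such gates, or by generating the key in a third basis that BB84 does not use~\cite{Shi,Sun25}.

These impossibility proofs share one premise: the basis used in each round is either fixed or made public. In this article we drop that premise and keep the signals and measurements unchanged. We prove three results, all with classical post-processing and against general attacks.
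\begin{enumerate}
\item Every one-copy distillable state gives a positive key rate. In particular, a two-qubit state gives a key if and only if it is entangled.
\item The six-state protocol gives a positive key rate for every QBER below $1/3$.
\item BB84 gives a positive key rate for every QBER below $3/14$.
\end{enumerate}
The first two results are optimal for qubits. We do not know whether the third is. All three concern the sign of the asymptotic rate, and the rates we obtain are very small.

Our construction draws on several earlier ideas. Protocols without basis announcement have been proposed before~\cite{Hwang,Englert,NPAB}, but to our knowledge none has passed the thresholds above. Our last step is Maurer's repetition protocol, which is known to extract a key from weak correlations~\cite{Maurer,MW}. We analyse it with the Chernoff criterion of Stasiuk, L\"utkenhaus and Tan~\cite{SLT}. Our six-state filter imitates, at the level of classical records, the parity checks followed by a complementary measurement used in Refs.~\cite{Sun25,Shi}. It relies on the fact, familiar from pseudo-pure states~\cite{Braunstein}, that a Hermitian operator becomes separable when enough of the identity is added. The new point is that this added noise has a negligible cost as long as the bases remain hidden.

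Section~\ref{sec:back} recalls the Bell-CHSH inequality, the security framework and local filtering. Section~\ref{sec:res} presents the protocol, characterizes the useful states and treats the six-state and BB84 protocols. Section~\ref{sec:conc} concludes.

\section{Background}
\label{sec:back}

\subsection{Bell-CHSH inequality}

Let $X,Y,Z$ be the Pauli operators, and let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the singular values of the correlation matrix $T$ of a two-qubit state $\rho$. The state violates the CHSH inequality for some measurements if and only if $\lambda_1^2+\lambda_2^2>1$~\cite{HHH95}. If each party measures along the two leading singular vectors, the average QBER is
\begin{equation}
Q=\tfrac14(2-\lambda_1-\lambda_2).
\label{eq:qber}
\end{equation}
The critical QBER of Ref.~\cite{Singh} corresponds to the line $\lambda_1+\lambda_2=\sqrt2$.

We write $\rho^\Gamma$ for the partial transpose on Bob's system. A state is \emph{one-copy distillable} if $\braket{\phi|\rho^\Gamma|\phi}<0$ for some vector $\phi$ of Schmidt rank two. For two qubits this is equivalent to entanglement~\cite{HHH96}.

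\subsection{Entanglement assisted QKD protocols}
\label{sec:qkd}

Alice and Bob measure each pair with fixed finite POVMs $\{M_x\}$ and $\{N_y\}$. An outcome includes the choice of basis. In the six-state protocol the POVM elements are the six Pauli eigenprojectors divided by $3$. In BB84 they are the four eigenprojectors of $X$ and $Z$ divided by $2$. We use $X,-Y,Z$ as Bob's observables, so that the ideal state is $\Phi^+$. The QBER $Q$ is the probability of disagreement in matching bases, averaged over the bases. Prepare-and-measure versions are included, since Alice can prepare her signals by measuring half of $\Phi^+$.

We use the following theorem of Renner (Ref.~\cite{Renner}, Sec.~6.5). Suppose the parties permute their pairs at random, test a random sample, and apply a fixed operation to each group of $b$ remaining pairs. This operation may use measurements, private randomness and public discussion, and it outputs classical values $C$ and $C'$. One-way error correction and privacy amplification then achieve the asymptotic rate
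\begin{equation}
r=\frac1b\min_{\rho\in\mathcal S}\big[H(C|E)-H(C|C')\big]
\label{eq:rate}
\end{equation}
against general attacks. Here $\mathcal S$ is the set of single-pair states compatible with the test. The entropies are evaluated on $b$ copies of a purification of $\rho$, and $E$ comprises the purifying systems and the public messages. A publicly discarded group contributes zero. Conversely, no key is possible if $\mathcal S$ contains a separable state~\cite{CLL}.

If only $Q$ is tested, $\mathcal S$ can be simplified by twirling. Let $U$ be drawn publicly and uniformly from a finite group of unitaries that permutes the POVM elements. Applying $U\otimes\bar U$ before the measurement is the same as relabelling the outcomes. Each party can do this privately, without revealing a basis. Eve's system together with $U$ is an extension of the twirled state, so it suffices to give her a purification of that state.

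For the six-state protocol, the Clifford group maps every state with QBER $Q$ to
\begin{equation}
\rho_Q=(1-2Q)\op{\Phi^+}{\Phi^+}+\tfrac Q2\,\id .
\label{eq:werner}
\end{equation}
For BB84, the group generated by $X$, $Z$ and the Hadamard gate gives a Bell-diagonal state $\rho_{Q,y}$. Its weights on $\Phi^+,\Phi^-,\Psi^+,\Psi^-$ are
\begin{equation}
(1-2Q+y,\;Q-y,\;Q-y,\;y),
\label{eq:bb84state}
\end{equation}
where $y\in[0,Q]$ is not observed.

\subsection{Local filtering}
\label{sec:filter}

A local filter is usually a quantum operation applied before the measurement~\cite{Gisin,VW}. We use only \emph{classical filters}. Given her record $\mathbf x=(x_1,\dots,x_n)$ of a block of $n$ rounds, Alice outputs a sign $s=\pm$ with probability $f_s(\mathbf x)$, and otherwise rejects the block. The output $s$ is described by the effect
\begin{equation}
F_s=\sum_{\mathbf x}f_s(\mathbf x)M_{\mathbf x},\qquad M_{\mathbf x}=M_{x_1}\otimes\dots\otimes M_{x_n}.
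\end{equation}
Any two nonnegative combinations of the $M_{\mathbf x}$ can be realized as $F_+$ and $F_-$, up to a common positive factor. This factor will affect only the size of the rate, so we omit it.

Bob's filter has output $t=\pm$ and effects $G_t$. If $\psi$ purifies $\rho^{\otimes n}$, Eve's unnormalized state for the outputs $(s,t)$ is
\begin{equation}
\sigma_{st}=\Tr_{AB}\big[(F_s\otimes G_t\otimes\id)\op{\psi}{\psi}\big],
\end{equation}
and we set $p_{st}=\Tr\sigma_{st}$.

Our filters are built from operators $\op{\phi}{\phi}+\eta\id$, where $\eta>0$ and $\phi$ need not be normalized. It is convenient to strengthen Eve as follows. Define $V_\phi=\bra{\phi}\oplus\sqrt\eta\,\id$, a map from the local space $\mathcal H$ to $\mathbb C\oplus\mathcal H$. Then $V_\phi^\dagger V_{\phi'}=\op{\phi}{\phi'}+\eta\id$. The vectors $\Psi_{\phi\chi}=(V_\phi\otimes V_\chi\otimes\id)\psi$ therefore satisfy
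\begin{multline}
\braket{\Psi_{\phi\chi}|\Psi_{\phi'\chi'}}\\
=\Tr\big[\rho^{\otimes n}(\op{\phi}{\phi'}+\eta\id)\otimes(\op{\chi}{\chi'}+\eta\id)\big].
\label{eq:gram}
\end{multline}
Tracing the outputs of $V_\phi$ and $V_\chi$ out of $\op{\Psi_{\phi\chi}}{\Psi_{\phi\chi}}$ gives Eve's actual state for the effect $(\op{\phi}{\phi}+\eta\id)\otimes(\op{\chi}{\chi}+\eta\id)$. We may thus hand her the whole vector $\Psi_{\phi\chi}$. This leaves $p_{st}$ unchanged and can only lower $H(C|E)$.

\section{Results}
\label{sec:res}

We work under the following assumptions.
\begin{enumerate}
\item The signals are finite dimensional and the measurement devices are trusted. Each copy is measured separately, with a fixed POVM.
\item The parties have private randomness and an authenticated public channel. They use no further shared secret and no quantum memory.
\end{enumerate}
Eve is unrestricted.

\subsection{QKD protocol using classical filtering}

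The protocol depends on a pair of filters, a block length $n$ and a repetition length $m$.
\begin{enumerate}
\item Alice and Bob measure all pairs. They disclose bases and outcomes only for a random test sample. If only $Q$ is tested, they relabel their outcomes as in Sec.~\ref{sec:qkd}.
\item They randomly divide the other rounds into groups of $m$ blocks of $n$ rounds. Each party filters every block and announces only whether it was rejected. A group is kept if no block was rejected, which leaves signs $s_1,\dots,s_m$ and $t_1,\dots,t_m$.
\item Alice draws a uniform private sign $C$ and announces $\mu_i=Cs_i$ for $i=1,\dots,m$. Bob accepts if all the products $\mu_it_i$ are equal, and calls their common value $C'$.
\item They apply one-way error correction and privacy amplification to the values $C$ and $C'$ of the accepted groups.
\end{enumerate}

Security is governed by two ratios,
\begin{equation}
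\mathcal A=\frac{2\Tr(\sqrt{\sigma_{++}}\sqrt{\sigma_{--}})}{p_{++}+p_{--}},\qquad
\gamma=\frac{p_{+-}+p_{-+}}{p_{++}+p_{--}}.
\end{equation}
Neither changes when a filter is rescaled, and $\mathcal A\le1$ by the Cauchy-Schwarz inequality. The following criterion is essentially Theorem~1 of Ref.~\cite{SLT}. We include a proof because we need $m$ to be uniform over a family of states.

\begin{lemma}
\label{lem:rep}
Let $\mathcal A_0>0$ and $0<\theta<1$. There are $m$ and $c>0$, depending only on $\mathcal A_0$ and $\theta$, such that
\begin{equation}
H(C|E)-H(C|C')\ge c
\end{equation}
on accepted groups whenever $\mathcal A\ge\mathcal A_0$ and $\gamma\le\theta\mathcal A$.
\end{lemma}

\begin{proof}
A group is accepted if $s_i=t_i$ for all $i$, or if $s_i=-t_i$ for all $i$. Hence $C\ne C'$ with conditional probability $\gamma^m/(1+\gamma^m)$. This is at most $\tfrac12$ and at most $(\theta\mathcal A)^m$. For $\theta^m\le\tfrac12$, the binary entropy bound $h(x)\le x\log_2(e/x)$ gives
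\begin{equation}
H(C|C')\le\mathcal A^m\theta^m\log_2\!\big[e(\theta\mathcal A_0)^{-m}\big].
\label{eq:bob}
\end{equation}

Now tell Eve whether $C=C'$. Given $C=C'$, the sign $C$ is uniform and she holds $\tau_C^{\otimes m}$, where
\begin{equation}
\tau_C=\frac{\sum_{\mu=\pm}\op{\mu}{\mu}\otimes\sigma_{C\mu,C\mu}}{p_{++}+p_{--}}.
\end{equation}
We have $\Tr\sqrt{\tau_+}\sqrt{\tau_-}=\mathcal A$. Let $P_{\rm err}$ be her minimal error probability in guessing $C$ from these states. Entropy is at least min-entropy, and $-\log_2(1-P_{\rm err})\ge P_{\rm err}$. Therefore $H(C|E)\ge P_{\rm err}/2$.

Write $\tau_+=\sum_iq_i\op{e_i}{e_i}$ in an orthonormal basis. Then $\tau_-=W\tau_+W$, where the Hermitian unitary $W$ flips $\mu$. Define
\begin{equation}
P(i,j)=q_i|\braket{e_i|W|e_j}|^2,\qquad P'(i,j)=P(j,i).
\end{equation}
These are the Nussbaum-Szko\l a distributions of $\tau_+$ and $\tau_-$. They satisfy $\sum\sqrt{PP'}=\mathcal A$ and~\cite{NS}
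\begin{equation}
P_{\rm err}\ge\tfrac14\sum\min\big(P^{\otimes m},P'^{\otimes m}\big).
\end{equation}
Consider $\ell=\ln(P/P')$ under the distribution $\sqrt{PP'}/\mathcal A$. Its mean vanishes, by the symmetry $i\leftrightarrow j$. Its variance is at most $8/\mathcal A$, because
\begin{equation}
P+P'=2\sqrt{PP'}\cosh(\ell/2)\ge\sqrt{PP'}\,\ell^2/4 .
\end{equation}
For independent copies $\ell_1,\dots,\ell_m$, Jensen's inequality gives
\begin{align}
\sum\min\big(P^{\otimes m},P'^{\otimes m}\big)&=\mathcal A^m\,\mathbb E\,e^{-|\ell_1+\dots+\ell_m|/2}\nonumber\\
&\ge\mathcal A^me^{-\sqrt{2m/\mathcal A}}.
\end{align}
Thus $H(C|E)\ge\tfrac18\mathcal A^me^{-\sqrt{2m/\mathcal A_0}}$. After division by $\mathcal A^m$, this bound decays subexponentially in $m$, while the bound~\eqref{eq:bob} decays exponentially. Any sufficiently large $m$ therefore works.
\end{proof}

In every application below, the acceptance probability and $H(C|C')$ are the same for all states in $\mathcal S$. By Eq.~\eqref{eq:rate}, it remains to find filters with $\mathcal A>\gamma$, uniformly on $\mathcal S$.

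\subsection{Characterization of the states that give a key}

A POVM is informationally complete if its elements span the Hermitian operators. If both POVMs have this property, the full test statistics determine the state, so that $\mathcal S=\{\rho\}$.

\begin{theorem}
\label{thm:main}
Let $\{M_x\}$ and $\{N_y\}$ be informationally complete, and let them contain positive multiples of $\op aa$ and $\op bb$, respectively. Suppose there are vectors $a',b'$ such that
\begin{equation}
|\braket{ab|\rho|a'b'}|^2>\braket{a'b|\rho|a'b}\braket{ab'|\rho|ab'}.
\label{eq:cond}
\end{equation}
Then the protocol gives a positive key rate for suitable classical filters and suitable $m$.
\end{theorem}

\begin{proof}
Define
\begin{align}
u&=\braket{ab|\rho|a'b'},& v_A&=\braket{a'b|\rho|a'b},\nonumber\\
w&=\braket{ab'|\rho|a'b},& v_B&=\braket{ab'|\rho|ab'}.
\end{align}
Choose the phase of $a'$ so that $u>0$. By Eq.~\eqref{eq:cond}, we can multiply $a'$ by a number strictly between $v_B/u$ and $u/v_A$, where $u/0=\infty$. After this rescaling, $u>v:=\max(v_A,v_B)$. Positivity of $\rho$ gives $|w|\le v$. Fix $n$ such that
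\begin{equation}
u^n>3v^n.
\label{eq:n}
\end{equation}

\emph{The filters.} Let $A,A',B,B'$ be the $n$-th tensor powers of $a,a',b,b'$. For $0<\delta\le1$, put
\begin{equation}
A_s=A+s\delta A',\qquad B_t=B+t\delta B',
\end{equation}
and take
\begin{equation}
F_s=\op{A_s}{A_s}+\eta\id,\qquad G_t=\op{B_t}{B_t}+\eta\id .
\label{eq:filters}
\end{equation}
We check that these are classical filters when $\eta=L\delta$, for a constant $L$ independent of $\delta$. Let $H_A=\op{A}{A'}+\op{A'}{A}$. By informational completeness, there are real coefficients such that
\begin{equation}
H_A=\sum_{\mathbf x}k(\mathbf x)M_{\mathbf x},\qquad \op{A'}{A'}=\sum_{\mathbf x}k'(\mathbf x)M_{\mathbf x}.
\end{equation}
Let $L$ exceed $|k|+|k'|$ and the corresponding quantity for Bob. Since $\sum_{\mathbf x}M_{\mathbf x}=\id$,
\begin{equation}
F_s=\op AA+\delta\sum_{\mathbf x}\big[L+sk(\mathbf x)+\delta k'(\mathbf x)\big]M_{\mathbf x}.
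\end{equation}
The coefficients in the sum are nonnegative, and $\op AA$ is a positive multiple of one $M_{\mathbf x}$. The same holds for $G_t$.

\emph{Eve's overlap.} Give Eve the vectors $\Psi_{st}=\Psi_{A_sB_t}$ of Sec.~\ref{sec:filter}. Define
\begin{align}
R_A^\pm&=\op AA+\eta\id\pm\delta^2\op{A'}{A'},\nonumber\\
J_A&=\op{A'}{A}-\op{A}{A'},
\end{align}
and define $R_B^\pm$, $J_B$ and $H_B$ in the same way. Then
\begin{align}
F_s&=R_A^++s\delta H_A,\nonumber\\
\op{A_+}{A_-}+\eta\id&=R_A^-+\delta J_A .
\end{align}
Let $\langle\cdot\rangle$ denote the expectation in $\rho^{\otimes n}$. Put $I=\langle R_A^+\otimes R_B^+\rangle>0$ and $\Xi=\langle H_A\otimes H_B\rangle$. The terms linear in $s$ or $t$ cancel in the sums
\begin{align}
\tfrac12(p_{++}+p_{--})&=I+\delta^2\Xi,\nonumber\\
\tfrac12(p_{+-}+p_{-+})&=I-\delta^2\Xi .
\label{eq:probs}
\end{align}
Let $K=\braket{\Psi_{++}|\Psi_{--}}$. The operators $R^\pm$ are Hermitian and the operators $J$ are anti-Hermitian, so Eq.~\eqref{eq:gram} gives
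\begin{equation}
\operatorname{Re}K=\langle R_A^-\otimes R_B^-\rangle+\delta^2\langle J_A\otimes J_B\rangle .
\end{equation}
Direct expansion yields
\begin{align}
\langle J_A\otimes J_B\rangle&=2\operatorname{Re}(u^n-w^n),\nonumber\\
\langle R_A^-\otimes R_B^-\rangle&=I-2\delta^2(v_A^n+v_B^n+\eta\zeta),
\end{align}
where $\zeta=\braket{a'|\rho_A|a'}^n+\braket{b'|\rho_B|b'}^n$. We obtain the exact identity $\operatorname{Re}K=I+2\delta^2\Delta$, with
\begin{equation}
\Delta=\operatorname{Re}(u^n-w^n)-v_A^n-v_B^n-\eta\zeta .
\label{eq:Delta}
\end{equation}
By Eq.~\eqref{eq:n}, $\Delta\ge u^n-3v^n-L\delta\zeta>0$ for small $\delta$. For such $\delta$ we have $|K|>I$.

\emph{The criterion.} Eve's states are pure, so
\begin{align}
\Tr\sqrt{\sigma_{++}}\sqrt{\sigma_{--}}&=\frac{|K|^2}{\sqrt{p_{++}p_{--}}}\nonumber\\
&>\frac{I^2}{I+\delta^2\Xi}\ge I-\delta^2\Xi .
\end{align}
By Eq.~\eqref{eq:probs} this says $\mathcal A>\gamma$, and Lemma~\ref{lem:rep} applies.
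\end{proof}

Equation~\eqref{eq:Delta} shows the mechanism. The filter tilts a product vector slightly towards an entangled one, and adds noise $\eta\id$ to make this classically realizable. The correlation between $s$ and $t$ and the leakage to Eve are then both of order $\delta^2$, with coefficients governed by $u^n$ and $v^n$. The noise is of order $\delta$, but it enters the comparison only at order $\delta^3$.

\begin{corollary}
\label{cor:all}
Every one-copy distillable state gives a positive key rate from single-copy measurements and classical post-processing. A two-qubit state does so if and only if it is entangled, and Pauli measurements in suitable local frames suffice.
\end{corollary}

\begin{proof}
Write the vector of Schmidt rank two as $\phi=a\otimes\bar b'+a'\otimes\bar b$, with $a$ and $b$ normalized. Then
\begin{equation}
0>\braket{\phi|\rho^\Gamma|\phi}=v_A+v_B+2\operatorname{Re}u .
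\end{equation}
Hence $|u|>\sqrt{v_Av_B}$, which is Eq.~\eqref{eq:cond}. Choose informationally complete POVMs containing multiples of $\op aa$ and $\op bb$. For qubits, take the Pauli measurements in frames where $a=b=\ket0$. Separable states give no key~\cite{CLL}.
\end{proof}

This result has a simple form in the $(\lambda_1,\lambda_2)$ plane of Ref.~\cite{Singh}. For a separable state, $T$ is a convex combination of rank-one matrices of norm at most one, so $\lambda_1+\lambda_2\le1$. Every state with
\begin{equation}
\lambda_1+\lambda_2>1
\end{equation}
therefore gives a key. The line cannot be lowered, because $(\id+\lambda_1X\otimes X+\lambda_2Z\otimes Z)/4$ is separable on and below it. The useful region includes every state that violates the CHSH inequality. Below the line, a state is useful exactly when it is entangled. No quantum filter is needed in either case.

\subsection{Example: the six-state protocol}

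\begin{theorem}
\label{thm:six}
With hidden bases and classical post-processing, the six-state protocol gives a positive key rate at QBER $Q\le\tfrac12$ if and only if $Q<\tfrac13$.
\end{theorem}

\begin{proof}
After twirling, the state is $\rho_Q$ of Eq.~\eqref{eq:werner}. It is separable for $\tfrac13\le Q\le\tfrac12$. For $Q<\tfrac13$, take $a=b=\ket0$ and $a'=b'=\ket1$. Each party applies the following rule to a block of $n$ rounds.
\begin{enumerate}
\item If all bases are $Z$ and all results are $0$, output a uniformly random sign.
\item If all bases are $Z$ and all results are $1$, output a uniformly random sign with probability $\delta^2$.
\item If all bases are $X$ or $Y$, and $Y$ occurs an even number $2j$ of times, then with probability $2^{1-n}\delta$ output $(-1)^j$ times the product of the $n$ eigenvalues.
\item Reject in all remaining cases.
\end{enumerate}
Expanding $\op01=(X+iY)/2$ gives Mermin's identity~\cite{Mermin},
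\begin{equation}
\op{0^n}{1^n}+\op{1^n}{0^n}=2^{1-n}\sum_P(-1)^jP,
\end{equation}
where $P$ runs over the $2^{n-1}$ Pauli strings of the third case. The effect of the rule is therefore $(2\cdot3^n)^{-1}$ times
\begin{multline}
\op{0^n}{0^n}+\delta^2\op{1^n}{1^n}\\
+\delta\big[\id+s(\op{0^n}{1^n}+\op{1^n}{0^n})\big].
\end{multline}
This is the filter~\eqref{eq:filters} with $\eta=\delta$. Bob's sign convention for $Y$ drops out, since $Y$ occurs an even number of times.

For $\rho_Q$ we have $u=(1-2Q)/2$, $v_A=v_B=Q/2$, $w=0$ and $\zeta=2^{1-n}$. By Eq.~\eqref{eq:Delta}, $\Delta>0$ is equivalent to
\begin{equation}
(1-2Q)^n>2Q^n+2\delta .
\label{eq:six}
\end{equation}
For $Q<\tfrac13$ this holds with large $n$ and small $\delta$. The proof of Theorem~\ref{thm:main} then gives $\mathcal A>\gamma$.
\end{proof}

Blocks of length $n$ thus tolerate every QBER below
\begin{equation}
Q_n=\frac1{2+2^{1/n}}.
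\end{equation}
Already $Q_2\approx29.3\%$ exceeds $27.6\%$. For instance, at $Q=0.28$, $n=2$ and $\delta=0.01$, Eq.~\eqref{eq:six} reads $0.1936>0.1768$. If the bases of these same records are announced, the key rate is zero under every classical protocol~\cite{SBE,MS,Shi}.

The construction extends to qudits. Consider the isotropic state $f\op{\Phi^+}{\Phi^+}+(1-f)\id/d^2$, verified by tomography and measured in $d+1$ mutually unbiased bases, in a dimension where these exist. The same vectors give $u=f/d$ and $v_A=v_B=(1-f)/d^2$, so Theorem~\ref{thm:main} applies for $f>1/(d+1)$. This means every error rate below $(d-1)/(d+1)$, which is the entanglement limit. With announced bases the exact threshold is the smaller value $(d-1)/(d+\varphi)$, where $\varphi$ is the golden ratio~\cite{MS}.

\subsection{Example: the BB84 protocol}

The BB84 measurement is not informationally complete, and it cannot realize the filters above for $n\ge2$. We use mixtures of tilted product vectors instead. Over long blocks these behave like coherent states, as in local asymptotic normality~\cite{GK}.

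For real $x$, let $\ket{\mathsf c(x)}$ be the unit vector with wave function proportional to $e^{-(z-x)^2}$. Then
\begin{equation}
\braket{\mathsf c(x)|\mathsf c(x')}=e^{-(x-x')^2/2}.
\end{equation}
We need one calculation for Gaussian states.

\begin{lemma}
\label{lem:gauss}
Let $\varrho_\pm$ be the average of $\op{\mathsf c(x)}{\mathsf c(x)}$ over a normal variable $x$ with mean $\pm x_0$ and variance $V\ge0$. Then
\begin{equation}
\Tr\sqrt{\varrho_+}\sqrt{\varrho_-}=\exp\Big[-\frac{x_0^2}{2(V+N(V))}\Big],
\end{equation}
where
\begin{equation}
N(V)=\frac14-\frac1{8\big(1+\sqrt{4V/(4V+1)}\,\big)}.
\end{equation}
The function $N$ increases from $N(0)=1/8$ to the limit $3/16$.
\end{lemma}

\begin{proof}
For $x_0=0$, the state has an integral kernel proportional to
\begin{equation}
\exp\Big[-\frac{(z-z')^2}2-\frac{(z+z')^2}{2(4V+1)}\Big].
\label{eq:kernel}
\end{equation}
Put $\kappa_\pm=1\pm\sqrt{4V/(4V+1)}$. Then $\kappa_++\kappa_-=2$ and $\kappa_+\kappa_-=1/(4V+1)$. The kernel
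\begin{equation}
\exp\big[-\tfrac12\kappa_+(z-z')^2-\tfrac12\kappa_-(z+z')^2\big]
\label{eq:root}
\end{equation}
equals $e^{-z^2}e^{(\kappa_+-\kappa_-)zz'}e^{-z'^2}$. It is therefore positive semidefinite, since $\kappa_+\ge\kappa_-$. A Gaussian integral shows that its operator square is proportional to~\eqref{eq:kernel}. Hence~\eqref{eq:root} is the square root of the state, up to normalization.

A displacement by $\pm x_0$ replaces $z+z'$ by $z+z'\mp2x_0$. The product of the two displaced kernels is $e^{-4\kappa_-x_0^2}$ times the product of the undisplaced ones. So the trace equals $e^{-4\kappa_-x_0^2}$. Finally,
\begin{equation}
V+N(V)=\frac1{4\kappa_+\kappa_-}-\frac1{8\kappa_+}=\frac1{8\kappa_-}.\qedhere
\end{equation}
\end{proof}

\begin{theorem}
\label{thm:bb84}
With hidden bases and classical post-processing, BB84 gives a positive key rate for every QBER $Q<3/14$.
\end{theorem}

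\begin{proof}
Put $\lambda=1-2Q$, so that the hypothesis reads $Q<3\lambda/8$. We construct one filter, used by both parties, that works for all the states $\rho_{Q,y}$.

\emph{The filter.} For real $\xi$, let $a_\xi=\ket0+\xi\ket1$. If $|\xi|\le\eta$, then
\begin{align}
E_\xi&:=\op{a_\xi}{a_\xi}+\eta\id\nonumber\\
&=\op00+\xi^2\op11\nonumber\\
&\quad+(\eta+\xi)\op{+}{+}+(\eta-\xi)\op{-}{-}
\end{align}
is a nonnegative combination of the BB84 projectors. Take $\epsilon>0$ and a finite grid $\Lambda\subset\mathbb R$, both to be fixed below. Set
\begin{align}
\xi(\alpha)&=\alpha\sqrt{(1-Q)/n},\qquad \eta=\max_{\alpha\in\Lambda}|\xi(\alpha)|,\nonumber\\
w_s(\alpha)&=\exp\big[-(Q+\lambda+\epsilon)\alpha^2+s\alpha\big].
\end{align}
Then
\begin{equation}
F_s=G_s=\sum_{\alpha\in\Lambda}w_s(\alpha)\,E_{\xi(\alpha)}^{\otimes n}
\end{equation}
is a classical filter. Apply the construction of Sec.~\ref{sec:filter} to each round separately, with the vectors $a_{\xi(\alpha)}$ and $a_{\xi(\beta)}$. Let $\Psi_{\alpha\beta}$ be the $n$-th tensor power of the resulting vector. We may give Eve the operators
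\begin{equation}
\sigma_{st}=\sum_{\alpha,\beta\in\Lambda}w_s(\alpha)w_t(\beta)\op{\Psi_{\alpha\beta}}{\Psi_{\alpha\beta}}.
\label{eq:bbsigma}
\end{equation}

\emph{Long blocks.} The state $\rho_{Q,y}$ has maximally mixed marginals. Its nonzero matrix elements, up to transposition, are
\begin{align}
\rho_{00,00}=\rho_{11,11}&=\tfrac{1-Q}2,& \rho_{00,11}&=\tfrac{1-3Q+2y}2,\nonumber\\
\rho_{01,01}=\rho_{10,10}&=\tfrac Q2,& \rho_{01,10}&=\tfrac{Q-2y}2 .
\end{align}
Let $k_0=(1-Q)/2+\eta+\eta^2$. For fixed $\Lambda$ we have $\eta=O(n^{-1/2})$, and Eq.~\eqref{eq:gram} for a single round gives
\begin{equation}
\braket{\Psi_{\alpha\beta}|\Psi_{\alpha'\beta'}}=k_0^n\big[1+\Omega/n+O(n^{-3/2})\big]^n
\end{equation}
uniformly in $y$, where
\begin{align}
\Omega={}&Q(\alpha\alpha'+\beta\beta')+(Q-2y)(\alpha\beta'+\alpha'\beta)\nonumber\\
&+(1-3Q+2y)(\alpha\beta+\alpha'\beta').
\end{align}
The Gram matrix divided by $k_0^n$ thus converges to $e^\Omega$. Introduce $S=\alpha+\beta$, $D=\alpha-\beta$, $g=Q-y$ and
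\begin{equation}
\omega=Q(\alpha^2+\beta^2)+2\lambda\alpha\beta,
\end{equation}
together with their primed versions. Then
\begin{equation}
\Omega=\tfrac12\big[\omega+\omega'-g(S-S')^2-y(D-D')^2\big].
\end{equation}
Hence $e^\Omega$ is the Gram matrix of the vectors
\begin{equation}
\Psi^\infty_{\alpha\beta}=e^{\omega/2}\ket{\mathsf c(\sqrt g\,S)}\otimes\ket{\mathsf c(\sqrt y\,D)}.
\end{equation}

\emph{The limiting source.} Replace $\Psi$ by $\Psi^\infty$ in Eq.~\eqref{eq:bbsigma}, and replace the sum by an integral over $\mathbb R^2$. The weight of the normalized projector at $(\alpha,\beta)$ is
\begin{multline}
w_s(\alpha)w_t(\beta)e^\omega\\
=\exp\big[-\tfrac\epsilon2S^2-\tfrac{2\lambda+\epsilon}2D^2+s\alpha+t\beta\big].
\label{eq:weight}
\end{multline}
The linear term is $sS$ if $s=t$, and $sD$ if $s=-t$. It follows that $p_{++}=p_{--}$, $p_{+-}=p_{-+}$ and
\begin{equation}
\ln\gamma=-\frac1{2\epsilon}+\frac1{2(2\lambda+\epsilon)}.
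\end{equation}
Given $s=t=\pm$, the variables $S$ and $D$ are independent. The distribution of $D$ does not depend on the sign, and $S$ is normal with mean $\pm1/\epsilon$ and variance $1/\epsilon$. Lemma~\ref{lem:gauss} applies with $x_0=\sqrt g/\epsilon$ and $V=g/\epsilon$. Writing $N=N(g/\epsilon)$, we obtain
\begin{equation}
\ln\mathcal A=-\frac g{2\epsilon(g+\epsilon N)}=-\frac1{2\epsilon}+\frac1{2(g/N+\epsilon)}.
\end{equation}
Therefore $\mathcal A>\gamma$ if and only if
\begin{equation}
g<2\lambda N(g/\epsilon).
\label{eq:bbcond}
\end{equation}
For $g<\lambda/4$ this holds because $N\ge1/8$. For $\lambda/4\le g\le Q$, the right-hand side is at least $2\lambda N(\lambda/(4\epsilon))$, which tends to $3\lambda/8>Q$ as $\epsilon\to0$. We can thus fix $\epsilon$ so that Eq.~\eqref{eq:bbcond} holds for all $y\in[0,Q]$. By continuity and compactness, $\mathcal A$ is bounded away from zero and $\gamma/\mathcal A$ is bounded away from one on this interval.

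\emph{Return to a finite protocol.} The integrands of the limiting source are jointly continuous in $(\alpha,\beta,y)$ in trace norm. Their norms are the integrable weights~\eqref{eq:weight}, which do not depend on $y$. Riemann sums over finite grids $\Lambda\times\Lambda$ therefore approximate the integrals in trace norm, uniformly in $y$. The inequality $\|\sqrt\sigma-\sqrt{\sigma'}\|_2^2\le\|\sigma-\sigma'\|_1$~\cite{PS} shows that $\mathcal A$ is approximated uniformly, and so is $\gamma$. Fix $\Lambda$ so that $\mathcal A$ and $\gamma/\mathcal A$ remain bounded away from zero and one, respectively.

For this grid, let $\mathsf G$ be the Gram matrix of the vectors in Eq.~\eqref{eq:bbsigma}, and let $\mathsf D_{st}$ be the diagonal matrix of weights $w_s(\alpha)w_t(\beta)$. By the polar decomposition, the four operators $\sigma_{st}$ are jointly isometric to $\sqrt{\mathsf G}\,\mathsf D_{st}\sqrt{\mathsf G}$. So $\mathcal A$ and $\gamma$ are continuous functions of $\mathsf G$, unchanged by rescaling it. Since $\mathsf G/k_0^n\to e^\Omega$ uniformly in $y$, both bounds persist for some finite $n$.

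Lemma~\ref{lem:rep} now supplies one repetition length for all $y$. The statistics of the $X$ and $Z$ measurements do not depend on $y$, so the rate~\eqref{eq:rate} is positive.
\end{proof}

By Eq.~\eqref{eq:qber}, two measurement bases per party suffice whenever $\lambda_1+\lambda_2>8/7$. The critical lines of Ref.~\cite{Singh} and of BB84 with announced bases and equal error rates lie at $\sqrt2$ and $6/5$, respectively.

\section{Conclusion}
\label{sec:conc}

We have shown that single-copy measurements and classical post-processing extract a secret key from every entangled two-qubit state, and from every one-copy distillable state. This extends the equivalence of Ref.~\cite{AMG} from individual to general attacks. It also settles the roles of the two resources considered in Ref.~\cite{Singh} for trusted devices. Bell-CHSH violation is always sufficient but is not necessary, and quantum filtering does not enlarge the set of useful two-qubit states.

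The thresholds of Refs.~\cite{SBE,MS,Shi} remain exact for protocols that announce the bases. Our results show that this announcement is responsible for the entire gap between $27.6\%$ and $1/3$ in the six-state protocol. It is also responsible for at least the part of the BB84 gap between $1/5$ and $3/14$.

Three questions remain open. First, we have not determined the BB84 threshold with hidden bases, which lies between $3/14$ and $1/4$. Second, our filters produce very weak correlations, and the acceptance probability decays exponentially with the repetition length. The resulting rates are far too small for practical use, and it would be valuable to know how much they can be improved. Third, we do not know whether states that are distillable only from several copies can give a key from single-copy measurements.

\end{document}
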